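\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\dd{\mathrm{d}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Bessel kernel determinants and random unitary circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the law of the transmission eigenvalues of a one-dimensional brickwork circuit of independent Haar distributed $2\times2$ unitary gates. At every depth, their negative logarithms form the Laguerre unitary ensemble. The result extends to a one-parameter family of gates, whose continuous-time limit produces exactly the Bessel point process at every positive time. Thus all Bessel kernel determinants of integer order are observables of a nearest-neighbor dynamics.

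We give three applications. The entanglement entropy of free fermions released from a domain wall grows as an explicit multiple of $\sqrt t$, with bounded fluctuations. The heat current in chains of Kipnis--Marchioro--Presutti type satisfies a Bessel analogue of the Amir--Corwin--Quastel formula, and the large deviation principle predicted by Derrida and Gerschenfeld. Finally, a directed polymer with independent uniform phases has Tracy--Widom fluctuations.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $\lambda_1<\lambda_2<\cdots$ be the points of the \textit{Bessel process} of order $\alpha$, that is, of the determinantal process on $(0,+\infty)$ with kernel
\be
\label{eq:kernel}
K_{\mathsf{Be}}(\lambda,\lambda')=\frac14\int_0^1\mathrm J_\alpha(\sqrt{\rho\lambda})\,\mathrm J_\alpha(\sqrt{\rho\lambda'})\,\dd\rho .
\ee
Its multiplicative statistics are the Fredholm determinants
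\be
Q_\sigma(r,\mu)=\E\prod_{i\geq1}\bigl(1-\sigma(r^{-2}\lambda_i+\mu)\bigr).
\ee
Ruzza~\cite{R} studied them for a large class of functions $\sigma$ which decay rapidly at $+\infty$. He proved that, wherever $Q_\sigma\neq0$, the function $v=-\partial_r\log Q_\sigma+\frac{r\mu}2-\frac{4\alpha^2-1}{8r}$ solves the integrable equation
\be
\label{eq:PDE}
(2v_r-\mu)\,v_\mu^2+\frac14v_{r\mu}^2-\frac12v_{rr\mu}\,v_\mu=\frac{\alpha^2}4,
\ee
and he expressed $Q_\sigma$ through an integro-differential Painlev\'e\,V equation.

These results are modeled on the Airy process. There, the determinant with the Fermi factor $\sigma(\lambda)=(1+\e^\lambda)^{-1}$ is the exact solution of a random dynamics, the Kardar--Parisi--Zhang (KPZ) equation with narrow wedge data~\cite{ACQ,BG}. This is the main reason for the interest in such determinants. In the Bessel case they are known from equilibrium problems, such as fermions near a hard wall~\cite{LLDMS} and thinned Laguerre-type ensembles~\cite{MSZ}. It is natural to ask which dynamics they solve. We answer this question for all integers $\alpha\geq0$ and for all $\sigma$ at once.

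Let $\Pi_\alpha$ be the projection of $\ell^2(\mathbb Z)$ onto the sites $x>\alpha$. The \textit{transmission eigenvalues} $T_1^{(\alpha)}\geq T_2^{(\alpha)}\geq\cdots$ of a unitary operator $U$ are the squares of the nonzero singular values of
\be
\Pi_\alpha\,U\,(1-\Pi_0),
\ee
which will always be compact. A \textit{gate on the bond $x$} is a $2\times2$ unitary matrix acting on the sites $x,x+1$. We consider two evolutions made of such gates.

\begin{itemize}
\item The \textit{brickwork circuit} of depth $d$ applies the layers $l=1,\dots,d$ in this order. The layer $l$ has one gate on each bond $x\equiv l-1\pmod 2$.
\item The \textit{flow} $U_t$ is driven by a Poisson process of points $(x,t',\tau,\phi)$ in $\mathbb Z\times(0,+\infty)\times(0,1)\times[0,2\pi)$, with intensity $\dd t'\,\frac{\dd\tau}\tau\,\frac{\dd\phi}{2\pi}$ for each $x$. Each point applies, at time $t'$ and on the bond $x$, the gate
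\be
\label{eq:gate}
\begin{pmatrix}\sqrt{1-\tau}&-\sqrt\tau\,\e^{-\ii\phi}\\ \sqrt\tau\,\e^{\ii\phi}&\sqrt{1-\tau}\end{pmatrix}.
\ee
The time-ordered product $U_t$ of the gates with $t'\leq t$ is well defined, see Section~\ref{sec:flow}.
\end{itemize}

\begin{assumption}
\label{assumption}
The gates of the brickwork circuit are independent copies of a random matrix $g\in\mathrm U(2)$. The law of $g$ is invariant under conjugation by diagonal unitary matrices, and there is $a>0$ such that $\PP(|g_{21}|^2\leq\tau)=\tau^a$ for $0\leq\tau\leq1$.
\end{assumption}

The Haar measure on $\mathrm U(2)$ satisfies this assumption with $a=1$.

Let $G$ be an infinite array of independent centered complex Gaussians with $\E|G_{ij}|^2=1$. Let $G^{m,n}$ be its upper left $m\times n$ corner, and let $\xi^{m,n}_1<\xi^{m,n}_2<\cdots$ be the nonzero eigenvalues of $G^{m,n}(G^{m,n})^*$. They form the \textit{Laguerre unitary ensemble}.

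\begin{theorem}
\label{thm:main}
\leavevmode
\begin{itemize}
\item[(i)] Consider a brickwork circuit of depth $d$ satisfying Assumption~\ref{assumption}. For $0\leq\alpha<d$ put $m=\lfloor\frac{d+1-\alpha}2\rfloor$. Then, jointly in $\alpha$,
\be
\bigl(T_i^{(\alpha)}\bigr)_i\ \overset{\mathrm{law}}=\ \bigl(\exp(-\xi_i^{m,m+\alpha}/a)\bigr)_{i=1}^m .
\ee
\item[(ii)] For every $t>0$ and every integer $\alpha\geq0$, the transmission eigenvalues of $U_t$ satisfy
\be
\bigl(T_i^{(\alpha)}\bigr)_{i\geq1}\ \overset{\mathrm{law}}=\ \bigl(\exp(-\lambda_i/4t)\bigr)_{i\geq1},
\ee
where $(\lambda_i)$ is the Bessel process of order $\alpha$. In particular,
\be
\label{eq:Qdyn}
\E\prod_{i\geq1}\Bigl(1-\sigma\bigl(\mu-\log T_i^{(\alpha)}\bigr)\Bigr)=Q_\sigma(2\sqrt t,\mu).
\ee
\end{itemize}
\end{theorem}

The proof occupies Sections~\ref{sec:network}--\ref{sec:proofmain}. We first comment on the statement and then describe three applications.

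\subsection{Remarks on Theorem~\ref{thm:main}}

\subsubsection{Meaning of the parameters}
In~\eqref{eq:Qdyn}, $r^2/4$ is time and the order of the Bessel functions is a position on the lattice. Hence~\eqref{eq:PDE} is a closed differential equation for the time evolution of the multiplicative statistics of transmission eigenvalues. No scaling limit is involved.

\subsubsection{Related models}
The Haar circuit goes back at least to the work of Saul, Kardar, and Read~\cite{SKR} on directed waves in random media. It also describes noisy free fermions and random linear optical networks. Random matrix methods have been applied to a domain wall in a mean-field version, where all sites are coupled~\cite{BPS}. In our setting $U$ is a band matrix with no unitary invariance, and to our knowledge the law of its transmission eigenvalues was not known.

One particular Bessel determinant already had a dynamical meaning. St\'ephan~\cite[Section~3.2]{St} identified the case $\alpha=0$, $\sigma(\lambda)=\e^{-\lambda}$ with a return amplitude of the Heisenberg chain, and related it to the current of the symmetric exclusion process. Borodin and Olshanski~\cite{BO} matched an observable of the asymmetric exclusion process with a multiplicative statistic of the discrete Laguerre ensemble. Like~\cite{BG}, these are identities between special expectations. In Theorem~\ref{thm:main} the whole point process is a function of the dynamics.

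\subsubsection{Method}
We change variables from the gates to one block of the scattering matrix, and then to the eigenvalues of its corners. The Jacobian turns out to be that of taking logarithms of these eigenvalues. This mechanism has antecedents in Lu's coordinates on Schubert cells~\cite{Lu}, in the Gelfand--Tsetlin description of the Ginzburg--Weinstein map~\cite{AM}, in the work of Bougerol and Jeulin on Brownian motion on triangular matrices~\cite{BJ}, and in the relation between products of truncated Haar matrices and Schur processes~\cite{BGS}. We use no result from these works. The argument depends on the law of the gates, and we do not prove universality beyond Assumption~\ref{assumption}.

\subsection{Growth of entanglement}

To treat both evolutions together, we assign to a circuit of depth $d$ the time $t=ad/2$. We write $T_i=T_i^{(0)}$.

\begin{theorem}
\label{thm:linear}
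Let $F$ be real and continuous on $[0,1]$ and $C^1$ on $(0,1)$, with $F(0)=0$ and $\sqrt{T(1-T)}\,F'(T)$ bounded. Let $S=\sum_iF(T_i)$, for the flow or for a circuit with fixed $a$. Then
\be
\lim_{t\to+\infty}\frac{\E S}{\sqrt t}=\frac2\pi\int_0^{+\infty}F(\e^{-k^2})\,\dd k,\qquad \sup_t\,\E\,\e^{|S-\E S|}<+\infty .
\ee
\end{theorem}

Fill the sites $x\leq0$ with free fermions and evolve them by $U$. The correlation matrix of the right half-line has nonzero eigenvalues $T_i$. The entanglement entropy between the two half-lines is therefore $S$ with $F(T)=-T\log T-(1-T)\log(1-T)$. By Theorem~\ref{thm:linear}, its fluctuations remain bounded and
\be
\E S\sim\sqrt{\frac t\pi}\,\biggl(\frac12+\sum_{j\geq1}\frac1j\Bigl(\frac1{\sqrt j}-\frac1{\sqrt{j+1}}\Bigr)\biggr).
\ee
Diffusive growth of entanglement in noisy fermion chains was derived by a semiclassical argument in~\cite{SBN}.

\subsection{Heat conduction}

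Place an energy $y_x\geq0$ at each site. We consider two dynamics.
\begin{itemize}
\item In the \textit{Kipnis--Marchioro--Presutti} (KMP) model~\cite{KMP}, an update of a bond splits the total energy of its two sites uniformly at random. We perform the updates in brickwork order, and assign the time $t=d/2$ to $d$ layers.
\item In the \textit{integrable heat conduction model}~\cite{FGK,FFG}, time is continuous. The site $x$ sends an amount $u\in(0,y_x)$ to each neighbor at rate $\dd u/u$.
\end{itemize}
The initial energies are independent and exponential, with mean $\theta_L>0$ for $x\leq0$ and mean $\theta_R\geq0$ for $x>0$. Let $\mathcal J_t$ be the net energy carried across the bond $0$ from left to right up to time $t$. When $\theta_R=0$, let $\mathcal Z_{t,\alpha}=\sum_{x>\alpha}y_x(t)$. On the infinite line, both are defined as limits in law from the closed chains $\{-R,\dots,R+1\}$ as $R\to\infty$. The existence of these limits is part of the next theorem.

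\begin{theorem}
\label{thm:heat}
Let $T_i^{(\alpha)}$ be as in Theorem~\ref{thm:main}(i), with $a=1$, for the KMP model, and as in Theorem~\ref{thm:main}(ii) for the integrable heat conduction model.
\begin{itemize}
\item[(i)] If $\theta_L=1$ and $\theta_R=0$, then $\mathcal Z_{t,\alpha}$ has the law of $\sum_iE_iT_i^{(\alpha)}$, where the $E_i$ are standard exponential variables, independent of each other and of the $T_i^{(\alpha)}$. In continuous time this gives
\be
\label{eq:ACQ}
\E\exp\bigl(-\e^{-\mu}\mathcal Z_{t,\alpha}\bigr)=Q_\sigma(2\sqrt t,\mu),\qquad\sigma(\lambda)=\frac1{1+\e^\lambda}.
\ee
\item[(ii)] For $-1/\theta_R<\zeta<1/\theta_L$,
\be
\label{eq:twotemp}
\E\,\e^{\zeta\mathcal J_t}=\E\prod_i\frac1{1-\omega T_i},\qquad\omega=\zeta(\theta_L-\theta_R)+\zeta^2\theta_L\theta_R .
\ee
\item[(iii)] If $\theta_R>0$, then $\mathcal J_t/\sqrt t$ satisfies a large deviation principle with speed $\sqrt t$ and rate function
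\be
j\mapsto\sup_{-1/\theta_R<\zeta<1/\theta_L}\bigl(\zeta j-\Lambda(\zeta)\bigr),\qquad\Lambda(\zeta)=-\frac2\pi\int_0^{+\infty}\log\bigl(1-\omega\,\e^{-k^2}\bigr)\dd k .
\ee
\end{itemize}
\end{theorem}

Formula~\eqref{eq:ACQ} is the Bessel counterpart of the formula of~\cite{ACQ,BG}. Together with~\cite[Corollary~1.4]{R}, it shows that the integro-differential Painlev\'e\,V equation determines the law of the transported heat, as the integro-differential Painlev\'e\,II equation determines that of the KPZ height.

Part~(iii) confirms, for these two models, the prediction which Derrida and Gerschenfeld~\cite{DG} obtained from macroscopic fluctuation theory for systems of KMP type. We know of no earlier proof for a model in this class. When all the energy starts at one site, the brickwork KMP model is a random walk in a Beta environment, which was solved by Barraquand and Corwin~\cite{BC}.

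\subsection{A directed polymer with random phases}

The preceding results concern the hard edge of the Laguerre ensemble. The soft edge gives our last application.

Fix $a>0$. Attach to each edge of $\mathbb Z^2$ a uniform phase, and to each vertex a variable $w\geq0$ with $\PP(w>u)=(1+u)^{-a}$, all independent. Consider the paths from $(1,1)$ to $(m,n)$ which increase one coordinate by one at each step. We regard them as coming from $(1,0)$ and continuing to $(m,n+1)$. Set
\be
Z_{m,n}=\sum_{\text{paths}}\ \prod_{\text{edges}}(\text{phase})\prod_{\substack{\text{vertices where the}\\ \text{path goes straight}}}\sqrt{1+w}\prod_{\substack{\text{vertices where}\\ \text{the path turns}}}\sqrt w .
\ee
Let $L_{m,n}$ be the last passage time from $(1,1)$ to $(m,n)$ with independent standard exponential weights.

\begin{theorem}
\label{thm:polymer}
For all $a,p>0$ there is $C$ such that, for each $n\geq2$, the two models can be coupled so that
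\be
\PP\Bigl(\max_{1\leq m\leq n}\bigl|a\log|Z_{m,n}|^2-L_{m,n}\bigr|>C\log n\Bigr)\leq n^{-p}.
\ee
In particular, if $\gamma\geq1$ and $n=\lfloor\gamma m\rfloor$, then
\be
\frac{a\log|Z_{m,n}|^2-(1+\sqrt\gamma)^2m}{\gamma^{-1/6}(1+\sqrt\gamma)^{4/3}m^{1/3}}
\ee
converges in law, as $m\to\infty$, to the GUE Tracy--Widom distribution.
\end{theorem}

Sums over directed paths with random signs or phases model tunneling in strongly localized systems~\cite{NSS,MKSW}. They are expected to belong to the KPZ class in spite of the cancellations between paths, and Tracy--Widom statistics have been observed numerically in the localized regime~\cite{SOP}. The rigorous analysis in~\cite{DES} concerns trees. To our knowledge, Theorem~\ref{thm:polymer} is the first proof of Tracy--Widom fluctuations for a lattice polymer with random phases.

\section{Probability and operator preliminaries}

\subsection{Corners of Wishart matrices}

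For $W\in\mathbb C^{m\times n}$, let $\Gamma(W)$ be the array consisting of
\begin{itemize}
\item the $\min(k,n)$ largest eigenvalues of the upper left $k\times k$ corner of $WW^*$, for $1\leq k\leq m$;
\item the $\min(k,m)$ largest eigenvalues of the upper left $k\times k$ corner of $W^*W$, for $1\leq k<n$.
\end{itemize}
The remaining eigenvalues of these corners vanish. The array has $mn$ entries. It takes values in the cone $\mathcal C_{m,n}$ defined by nonnegativity and by Cauchy's interlacing inequalities, where the level $k=m$ of the first family also serves as the level $k=n$ of the second.

\begin{lemma}
\label{lemma:GT}
The image under $\Gamma$ of Lebesgue measure on $\mathbb C^{m\times n}$ is a constant multiple of Lebesgue measure on $\mathcal C_{m,n}$.
\end{lemma}

\begin{proof}
By symmetry we may assume $m\leq n$. Write $W=V\Sigma V'^*$, where $V,V'$ are unitary and $\Sigma$ has diagonal entries $\sqrt{z_1},\dots,\sqrt{z_m}$. Let $\mathcal V(z)=\prod_{i<j}|z_i-z_j|$. Lebesgue measure is obtained by taking $V,V'$ independent and Haar distributed, and giving $z$ a density proportional to $\mathcal V(z)^2\prod_iz_i^{n-m}$.

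The eigenvalues of the corners of a Haar conjugate of a fixed Hermitian matrix are uniformly distributed on the Gelfand--Tsetlin polytope of its spectrum; see~\cite{Ba}, and~\cite{De} for spectra with multiplicities. By Weyl's dimension formula, the polytopes of $WW^*$ and $W^*W$ have volumes proportional to $\mathcal V(z)$ and $\mathcal V(z)\prod_iz_i^{n-m}$. Their product cancels the density of $z$.
\end{proof}

We shall also use two known facts.
\begin{itemize}
\item[(H)] For fixed $\alpha$ and $m\to\infty$, the sequence $(4m\,\xi_i^{m,m+\alpha})_i$ converges in finite-dimensional distributions to the Bessel process of order $\alpha$~\cite{F,TW}.
\item[(S)] For fixed $n$, the sequences $(\max_i\xi_i^{m,n})_{m\geq1}$ and $(L_{m,n})_{m\geq1}$ have the same law~\cite{DW}. With the centering and scaling of Theorem~\ref{thm:polymer}, $L_{m,\lfloor\gamma m\rfloor}$ converges to the GUE Tracy--Widom distribution~\cite{J}.
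\end{itemize}

\subsection{Exponential moments of linear statistics}

The following bound is of the same kind as those in~\cite{BD}.

\begin{lemma}
\label{lemma:exp}
Let $(\xi_i)$ be the determinantal process of a finite rank orthogonal projection $\mathcal K$. Let $f$ be real and bounded, and let $S=\sum_if(\xi_i)$. Then
\[
\log\E\,\e^{S-\E S}\leq\tfrac12\e^{2\|f\|_\infty}\operatorname{Var}S .
\]
\end{lemma}

\begin{proof}
Let $0\leq u\leq1$ and $\rho=\e^{uf/2}$. Tilting the law by $\e^{uS}$ gives the determinantal process of the projection $\mathcal K_u$ onto $\rho\operatorname{ran}\mathcal K$. Hence $\partial_u^2\log\E\,\e^{uS}=\|(1-\mathcal K_u)f\mathcal K_u\|_{\mathrm{HS}}^2$. Since $\mathcal K_u=\rho\mathcal K\rho^{-1}\mathcal K_u$ and $(1-\mathcal K_u)\rho\mathcal K=0$, we have
\[
(1-\mathcal K_u)f\mathcal K_u=(1-\mathcal K_u)\,\rho\,(1-\mathcal K)f\mathcal K\,\rho^{-1}\mathcal K_u .
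\]
The second derivative is thus at most $\e^{2\|f\|_\infty}\operatorname{Var}S$, and we integrate twice in $u$.
\end{proof}

\section{Rectangular networks}\label{sec:network}

Let $s_{ij}$, for $i,j\geq1$, be points of the open unit disk $\mathbb D$, and let $c_{ij}=\sqrt{1-|s_{ij}|^2}$. We call $i$ the row index and $j$ the column index. At the vertex $(i,j)$ we impose the unitary relation
\be
\label{eq:vertex}
h_{i,j}=c_{ij}\,h_{i,j-1}+s_{ij}\,v_{i-1,j},\qquad v_{i,j}=-\overline{s_{ij}}\,h_{i,j-1}+c_{ij}\,v_{i-1,j}.
\ee
The rectangle $i\leq m$, $j\leq n$ maps the inputs $(h_{\cdot,0},v_{0,\cdot})$ to the outputs $(h_{\cdot,n},v_{m,\cdot})$ by a unitary matrix
\[
\begin{pmatrix}A&\widetilde W\\ \ast&B\end{pmatrix}.
\]
The blocks $A=A^{m,n}$ and $B=B^{m,n}$ are lower triangular with positive diagonals, and
\be
\label{eq:unitarity}
AA^*=1-\widetilde W\widetilde W^*,\qquad B^*B=1-\widetilde W^*\widetilde W .
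\ee
Let $\eta^{m,n}$ be the increasing list of nonzero eigenvalues of $-\log(AA^*)$, or equivalently of $-\log(BB^*)$. Let $W$ be the matrix $\widetilde W$ with its columns in reverse order.

\begin{lemma}
\label{lemma:jacobian}
The map $(s_{ij})\mapsto W$ is a diffeomorphism of $\mathbb D^{m\times n}$ onto $\{\|W\|<1\}$, and
\be
\label{eq:jacobian}
\prod_{i,j}\frac{\dd^2s_{ij}}{1-|s_{ij}|^2}=\frac{\dd W}{\prod_{z\in\Gamma(W)}(1-z)} .
\ee
Moreover, if $\Delta_k$ denotes the upper left principal minor of order $k$, then
\be
\label{eq:minors}
\Delta_k(1-WW^*)=\prod_{i\leq k}\prod_{j=1}^nc_{ij}^2,\qquad\Delta_k(1-W^*W)=\prod_{i=1}^m\prod_{j>n-k}c_{ij}^2 .
\ee
\end{lemma}

\begin{proof}
Consider first the column $j$ alone. It gives $h_{\cdot,j}=A_jh_{\cdot,j-1}+v_{0,j}u_j$. Here $A_j$ is lower triangular with diagonal $(c_{ij})_i$, and the vector $u_j$ has entries $s_{ij}c_{1j}\cdots c_{i-1,j}$. By unitarity $A_jA_j^*=1-u_ju_j^*$, so that $\Delta_i(1-u_ju_j^*)=c_{1j}^2\cdots c_{ij}^2$. The map $(s_{ij})_i\mapsto u_j$ is a triangular diffeomorphism of $\mathbb D^m$ onto the unit ball of $\mathbb C^m$, and
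\be
\label{eq:column}
\prod_{i=1}^m\frac{\dd^2s_{ij}}{c_{ij}^2}=\frac{\dd u_j}{\prod_{i=1}^m\Delta_i(1-u_ju_j^*)} .
\ee

Now put $P_0=1$, $P_k=A_nA_{n-1}\cdots A_{n+1-k}$, and $X_k=P_kP_k^*$, so that $P_n=A$. Writing $j=n+1-k$, the $k$th column of $W$ is $W_k=P_{k-1}u_j$, and
\be
\label{eq:X}
X_k=P_{k-1}(1-u_ju_j^*)P_{k-1}^*=1-\sum_{l\leq k}W_lW_l^* .
\ee
Given $W_1,\dots,W_{k-1}$, the map $u_j\mapsto W_k$ is a linear bijection from the unit ball onto the set where $X_k>0$, and $\dd W_k=\det X_{k-1}\,\dd u_j$. This proves the first assertion.

Since $P_{k-1}$ is lower triangular, $\Delta_i(X_k)=\Delta_i(X_{k-1})\Delta_i(1-u_ju_j^*)$. By~\eqref{eq:X}, we also have $\det X_k=\Delta_k(1-W^*W)$. These two identities give~\eqref{eq:minors}. They also show that the product of~\eqref{eq:column} over $j$ equals
\be
\label{eq:productform}
\frac{\dd W}{\prod_{i=1}^m\Delta_i(1-WW^*)\prod_{k=1}^{n-1}\Delta_k(1-W^*W)},
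\ee
which is~\eqref{eq:jacobian}.
\end{proof}

A \textit{staircase} is a finite sequence of points $(m,n)\in\mathbb Z_{\geq1}^2$ in which each step either decreases $m$ by one or increases $n$ by one.

\begin{proposition}
\label{prop:network}
Let $a_i,b_j$ be real numbers with $a_i+b_j>0$. Let the $s_{ij}$ be independent, with densities $\pi^{-1}(a_i+b_j)(1-|s|^2)^{a_i+b_j-1}$. Let $\widehat\xi^{m,n}$ be defined as $\xi^{m,n}$, but from the array $\widehat G_{ij}=G_{ij}/\sqrt{a_i+b_j}$. Along any staircase, the families $(\eta^{m,n})$ and $(\widehat\xi^{m,n})$ have the same joint law.
\end{proposition}

\begin{proof}
\textit{Step 1: two consecutive points.}
Fix $m,n$. Let $\Gamma'$ be obtained from $\Gamma(W)$ by applying $z\mapsto-\log(1-z)$ to each entry. This function is increasing, so it maps the part of $\mathcal C_{m,n}$ where all entries are less than $1$ onto $\mathcal C_{m,n}$. Its differential is $\dd z/(1-z)$. By Lemmas~\ref{lemma:GT} and~\ref{lemma:jacobian}, the image of the measure~\eqref{eq:jacobian} under $\Gamma'$ is therefore a multiple of Lebesgue measure on $\mathcal C_{m,n}$.

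For an array in $\mathcal C_{m,n}$, let $p_k$ and $q_k$ be the sums of the entries at level $k$ of its first and second family, with $p_0=q_0=0$ and $q_n=p_m$. With respect to~\eqref{eq:jacobian}, the law of $(s_{ij})$ has a density proportional to $\prod c_{ij}^{2(a_i+b_j)}$. By~\eqref{eq:minors}, the density of $\Gamma'$ is proportional to
\be
\label{eq:density}
\exp\biggl(-\sum_{k=1}^ma_k(p_k-p_{k-1})-\sum_{k=1}^nb_{n+1-k}(q_k-q_{k-1})\biggr).
\ee

Let $H$ be $\widehat G^{m,n}$ with its columns in reverse order. Its density is proportional to
\be
\label{eq:gauss}
\exp\biggl(-\sum_ka_k(HH^*)_{kk}-\sum_kb_{n+1-k}(H^*H)_{kk}\biggr).
\ee
By Lemma~\ref{lemma:GT}, $\Gamma(H)$ also has a density proportional to~\eqref{eq:density}. Thus $\Gamma'$ and $\Gamma(H)$ have the same law.

By triangularity, the $k\times k$ corner of $AA^*=1-WW^*$ is $A^{k,n}(A^{k,n})^*$. Hence $(\eta^{k,n})_{k\leq m}$ has the law of $(\widehat\xi^{k,n})_{k\leq m}$. The relations~\eqref{eq:vertex} are symmetric under the exchange of rows and columns together with $s\mapsto-\overline s$. So $(\eta^{m,k})_{k\leq n}$ has the law of $(\widehat\xi^{m,k})_{k\leq n}$ as well. In particular, the two families have the same law at any two consecutive points of a staircase.

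\textit{Step 2: the Markov property.}
It remains to show that both families are Markov chains along a staircase. Fix one of its points $(m,n)$. By~\eqref{eq:minors} and~\eqref{eq:productform}, the density of $W$ is a function of $WW^*$ times a function of $W^*W$. The singular value decomposition then shows that $WW^*$ and $W^*W$ are conditionally independent given $\eta^{m,n}$. By~\eqref{eq:unitarity} and the uniqueness of triangular factorizations, the same holds for $A^{m,n}$ and $B^{m,n}$.

If $m'\leq m$ and $n'\geq n$, then $A^{m',n'}$ is a function of $A^{m,n}$ and of the $s_{ij}$ with $i\leq m$, $j>n$. If $m'\geq m$ and $n'\leq n$, then $B^{m',n'}$ is a function of $B^{m,n}$ and of the $s_{ij}$ with $i>m$, $j\leq n$. These two sets of variables are independent of each other and of the rectangle. Thus the past and the future of the staircase are conditionally independent given $\eta^{m,n}$.

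The same argument applies to $\widehat\xi$, with $HH^*$ and $H^*H$ in place of $A$ and $B$, because~\eqref{eq:gauss} has the same product form.
\end{proof}

\section{The continuous-time flow}\label{sec:flow}

Fix $t>0$. Let $\Xi$ be the set of Poisson points with $t'\leq t$, and let $g_p$ be the gate of the point $p$, regarded as an operator on $\ell^2(\mathbb Z)$. For $\Xi'\subset\Xi$ set
\be
\label{eq:dyson}
U(\Xi')=1+\sum_{k\geq1}\ \sum_{p_1<\dots<p_k}(g_{p_k}-1)\cdots(g_{p_1}-1),
\ee
where the points belong to $\Xi'$ and are ordered by time. For finite $\Xi'$, this is the time-ordered product of the gates. We define $U_t=U(\Xi)$.

For an integer $N$, put $a=t/N$. For each bond $x$ and each $1\leq l\leq N$, select the point with the largest $\tau$ among those on the bond $x$ with $(l-1)a<t'\leq la$. Place its gate in the layer $2l-1$ if $x$ is even, and in the layer $2l$ if $x$ is odd. The selected $\tau$ is at most $u$ with probability $\exp(-a\int_u^1\dd\tau/\tau)=u^a$. We thus obtain a brickwork circuit $U^N$ of depth $2N$ which satisfies Assumption~\ref{assumption}.

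\begin{lemma}
\label{lemma:flow}
\leavevmode
\begin{itemize}
\item[(i)] Almost surely, for every $\Xi'\subset\Xi$, the series~\eqref{eq:dyson} converges entrywise to a unitary operator. If $\Xi_R$ increases to $\Xi$, then $[\Pi_0,U(\Xi_R)]\to[\Pi_0,U_t]$ in trace norm.
\item[(ii)] As $N\to\infty$, $[\Pi_0,U^N]\to[\Pi_0,U_t]$ in trace norm, in probability.
\end{itemize}
\end{lemma}

\begin{proof}
Let $|\cdot|_1$ be the sum of the moduli of all entries of a matrix. This norm is submultiplicative and dominates the trace norm. We have $|g_p-1|_1\leq4\sqrt\tau$ and $\int_0^\delta4\sqrt\tau\,\dd\tau/\tau=8\sqrt\delta$.

\textit{(i)} A term of~\eqref{eq:dyson} vanishes unless consecutive bonds differ by at most one. At most $k3^k$ such sequences of $k$ bonds visit a given bond. The expected sum of the norms of the corresponding terms is therefore at most $k(24t)^k/k!$, which is summable in $k$.

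Apart from the identity, only the terms which visit the bond $x-1$ or $x$ contribute to the row and column $x$. Along an exhaustion of $\Xi'$ by finite sets, every row and column thus converges in $\ell^1$. The unitary operators and their adjoints converge strongly, so the limit is unitary. Only the terms which visit the bond $0$ contribute to the commutator with $\Pi_0$. The last claim follows by dominated convergence.

\textit{(ii)} Call a gate \textit{retained} if $|x|\leq R$ and $\tau>1/R$. Let $U^{N,R}$ and $U_t^R$ be obtained from $U^N$ and $U_t$ by deleting all other gates. Expand $U^N$ as in~\eqref{eq:dyson}. In a nonzero term the layers are strictly increasing, which leaves at most $(2N)^k/k!$ choices of layers. A term which visits the bond $0$ and contains a deleted gate either has $k>R$ or contains a gate with $\tau\leq1/R$. Consequently
\[
\E\bigl|[\Pi_0,U^N-U^{N,R}]\bigr|_1\leq\sum_{k\geq1}k\bigl(kR^{-1/2}+1_{k>R}\bigr)\frac{(48t)^k}{k!},
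\]
and this tends to zero as $R\to\infty$, uniformly in $N$.

For fixed $R$ there are finitely many retained points. For large $N$ they lie in different time windows, so all of them are selected and their order is preserved. Then $U^{N,R}=U_t^R$, and we conclude by~(i).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

\textit{(i)} Label the gate on the bond $x$ in the layer $l$ by the pair $(i,j)$ with $x=j-i$ and $l=i+j-1$. Fix $\alpha$, let $m$ be as in the statement, and put $n=m+\alpha$. The first gate on the bond $0$ is $(1,1)$, and the last gate on the bond $\alpha$ is $(m,n)$.

The inputs of the gate $(i,j)$ come from $(i,j-1)$ and $(i-1,j)$. The gates with $i\leq0$ or $j\leq0$ can therefore be applied before all others. None of them lies on the bond $0$, so their product commutes with $\Pi_0$. Likewise, the remaining gates with $i>m$ or $j>n$ can be applied last, and their product commutes with $\Pi_\alpha$. Removing both groups does not change the transmission eigenvalues.

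We are left with the rectangle $1\leq i\leq m$, $1\leq j\leq n$. At the gate $(i,j)$, call $h_{i,j-1},v_{i-1,j}$ the inputs at the sites $x,x+1$, and $v_{i,j},h_{i,j}$ the outputs at the sites $x,x+1$. Then
\[
h_{i,j}=g_{21}h_{i,j-1}+g_{22}v_{i-1,j},\qquad v_{i,j}=g_{11}h_{i,j-1}+g_{12}v_{i-1,j}.
\]
The inputs $h_{i,0}$ and $v_{0,j}$ sit at the sites $1-i\leq0$ and $j>0$. The outputs $h_{i,n}$ and $v_{m,j}$ sit at the sites $n-i+1>\alpha$ and $j-m\leq\alpha$. Sites outside $\{1-m,\dots,n\}$ are untouched. Thus the transmission eigenvalues are the squared singular values of the block $h_{\cdot,0}\mapsto h_{\cdot,n}$.

We now remove the phases of $g_{21}$ and $g_{12}$. Let $\varphi_{i,j}$ be the product of $g_{21}/|g_{21}|$ over the gates $(i,1),\dots,(i,j)$. Let $\chi_{i,j}$ be the product of $g_{12}/|g_{12}|$ over the gates $(1,j),\dots,(i,j)$. By unitarity, the amplitudes $h_{i,j}/\varphi_{i,j}$ and $v_{i,j}/\chi_{i,j}$ satisfy~\eqref{eq:vertex} with
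\[
c_{ij}=|g_{21}|,\qquad s_{ij}=g_{22}\,\frac{|g_{21}|}{g_{21}}\cdot\frac{\chi_{i-1,j}}{\varphi_{i,j-1}} .
\]
Conjugation by a diagonal unitary matrix fixes $g_{22}$ and rotates $g_{21}$. So $g_{22}|g_{21}|/g_{21}$ has a rotation invariant law. The last factor is a phase which depends only on earlier gates. It follows that the $s_{ij}$ are independent, with density $\frac a\pi(1-|s|^2)^{a-1}$. They do not depend on $\alpha$.

We have shown that $(-\log T_i^{(\alpha)})_i=\eta^{m,n}$. As $\alpha$ increases, the points $(m,n)$ form a staircase. Proposition~\ref{prop:network}, with $a_i=a$ and $b_j=0$, proves the claim.

\textit{(ii)} We have $\Pi_\alpha U(1-\Pi_0)=\Pi_\alpha[\Pi_0,U](1-\Pi_0)$. By Lemma~\ref{lemma:flow}, each singular value of this block of $U^N$ converges in probability to the corresponding one for $U_t$. By~(i), the transmission eigenvalues of $U^N$ are distributed as $\exp(-N\xi_i^{m,m+\alpha}/t)$, where $m/N\to1$. The claim follows from~(H).\qed

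\section{Proof of Theorem~\ref{thm:linear}}

The hypotheses give $|F(T)|\leq C\sqrt T$. They also imply that $b(k)=F(\e^{-k^2})$ satisfies $|b(k)|+|b'(k)|\leq C(1+k)\e^{-k^2/2}$.

Consider first a circuit, and put $n=\lfloor\frac{d+1}2\rfloor$. By Theorem~\ref{thm:main}, $S$ has the law of $\sum_if(\xi_i^{n,n})$ with $f(x)=b(\sqrt{x/a})$. Let $\ell_k(x)=\e^{-x/2}\mathrm L_k(x)$ be the Laguerre functions. The process $\xi^{n,n}$ is determinantal, with the projection kernel
\be
\label{eq:CD}
K_n(x,y)=\sum_{k<n}\ell_k(x)\ell_k(y)=n\,\frac{\ell_{n-1}(x)\ell_n(y)-\ell_n(x)\ell_{n-1}(y)}{x-y}.
\ee

\textit{Fluctuations.}
We claim that
\[
\operatorname{Var}S=\frac12\iint\bigl(f(x)-f(y)\bigr)^2K_n(x,y)^2\,\dd x\,\dd y
\]
is bounded uniformly in $n\geq1$ and $0<a\leq a_0$, for any fixed $a_0$.

By~\eqref{eq:CD}, $\iint(x-y)^2K_n^2=2n^2$, so the region $|x-y|\geq n/2$ contributes $O(1)$. Since $\iint K_n^2=n$, the region $x,y\geq n/2$ contributes $O(n\e^{-n/2a})$. What remains lies in $x,y\leq n$. There we use the standard bounds
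\[
|\ell_n(x)|\leq C(nx)^{-1/4},\qquad n|\ell_n(x)-\ell_{n-1}(x)|=x\e^{-x/2}\bigl|\mathrm L^{(1)}_{n-1}(x)\bigr|\leq C(nx)^{1/4},
\]
valid for $0<x\leq n$; see~\cite[Lemma~1.5.3]{Th}. They give
\[
|K_n(x,y)|\leq C\,\frac{(x/y)^{1/4}+(y/x)^{1/4}}{|x-y|}.
\]
After the substitution $x=ak^2$, $y=al^2$, this region contributes at most
\[
C\int_0^{+\infty}\!\!\int_0^{+\infty}\Bigl(\frac{b(k)-b(l)}{k-l}\Bigr)^2\dd k\,\dd l<+\infty .
\]
This proves the claim. Lemma~\ref{lemma:exp}, applied to $\pm f$, now bounds $\E\,\e^{|S-\E S|}$ with the same uniformity.

For the flow, let $S_N$ be the statistic of the circuit $U^N$. By Lemma~\ref{lemma:flow}, its sequence $(\sqrt{T_i})_i$ converges in $\ell^1$, in probability, to that of $U_t$. Since $F$ is continuous and $|F(T)|\leq C\sqrt T$, we get $S_N\to S$ in probability. The uniform bound on $\E\,\e^{|S_N-\E S_N|}$ then gives $\E S_N\to\E S$. By Fatou's lemma the bound passes to the limit, with a constant independent of $t$.

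\textit{Mean.}
For $q>0$, the Laplace transform of the Hille--Hardy formula is
\[
\sum_{k\geq0}z^k\int_0^{+\infty}\e^{-qx}\ell_k(x)^2\,\dd x=(1-z)^{-1/2}\bigl((1+q)^2-z(1-q)^2\bigr)^{-1/2}.
\]
The second factor is analytic beyond the unit circle, so the $k$th coefficient is asymptotic to $(4\pi qk)^{-1/2}$. Taking $q=p/a$ and summing over $k<n$, we find for every $p>0$
\be
\label{eq:moments}
\lim_{t\to+\infty}\frac1{\sqrt t}\,\E\sum_iT_i^p=\frac1{\sqrt{\pi p}}=\frac2\pi\int_0^{+\infty}\e^{-pk^2}\dd k .
\ee
For the flow, \eqref{eq:kernel} and Weber's integral give $\E\sum_iT_i^p=\int_0^{t/p}\e^{-2u}\mathrm I_0(2u)\,\dd u$, where $\mathrm I_0$ is the modified Bessel function. So~\eqref{eq:moments} holds in this case too.

The finite measures $t^{-1/2}\,\E\sum_iT_i^{1/4}\delta_{T_i}$ on $[0,1]$ thus converge in moments, and hence weakly. Testing them against the continuous function $F(T)/T^{1/4}$ completes the proof.\qed

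\section{Proof of Theorem~\ref{thm:heat}}

We work on the sites $\{-R,\dots,R+1\}$. Let $U$ be the Haar circuit or the flow, with only the gates on the bonds $|x|\leq R$. Let $\psi$ have independent centered complex Gaussian entries, independent of $U$, with variance $\theta_L$ for $x\leq0$ and $\theta_R$ for $x>0$.

\begin{lemma}
The energies $y_x=|(U\psi)_x|^2$ evolve as the KMP model for the Haar circuit, and as the integrable heat conduction model for the flow.
\end{lemma}

\begin{proof}
The initial law is the required one. Consider a gate acting on a nonzero pair of amplitudes. Let $p$ and $p'$ be the fractions of their energy at the left site before and after the gate. For a Haar gate $p'$ is uniform, whatever the amplitudes are. This is the KMP rule.

Under the measure $\dd\tau\,\dd\phi/2\pi$, the first row of~\eqref{eq:gate} defines a uniform point of the complex projective line. Express this point in an orthonormal basis adapted to the pair of amplitudes. The measure becomes $\dd p'\,\dd\phi'/2\pi$, for a suitable angle $\phi'$, and
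\[
\tau=\bigl|\sqrt{p(1-p')}-\sqrt{p'(1-p)}\,\e^{\ii\phi'}\bigr|^2 .
\]
The average of $1/\tau$ over $\phi'$ is $1/|p-p'|$. Thus jumps from $p$ to $p'$ occur at rate $\dd p'/|p-p'|$. This depends only on the energies, and is the rate $\dd u/u$ of sending an amount $u$ in either direction. These rates determine the law of the process, because the total energy is conserved and the generator preserves the polynomials of each degree.
\end{proof}

\textit{(i)} If $\theta_R=0$, the energy to the right of $\alpha$ is $\|\Pi_\alpha U(1-\Pi_0)\psi\|^2$. By the singular value decomposition and the unitary invariance of Gaussian vectors, it has the law of $\sum_iE_iT_i^{(\alpha)}$.

As $R\to\infty$, the sequence $\bigl((T_i^{(\alpha)})^{1/2}\bigr)_i$ converges in $\ell^1$ to that of the infinite system. For the flow this is Lemma~\ref{lemma:flow}(i), and for a circuit the sequence is eventually constant. This proves the identity in law. Averaging over the $E_i$ and using~\eqref{eq:Qdyn} gives~\eqref{eq:ACQ}.

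\textit{(ii)} We argue as for the Levitov--Lesovik formula~\cite{LL}. The current is $\|\Pi_0U\psi\|^2-\|\Pi_0\psi\|^2$. By the cosine--sine decomposition of $U$, it has the law of
\be
\label{eq:channels}
\sum_i\Bigl(T_i\bigl(|\beta_i|^2-|\beta_i'|^2\bigr)+2\sqrt{T_i(1-T_i)}\,\operatorname{Re}\bigl(\beta_i\overline{\beta_i'}\bigr)\Bigr).
\ee
Here $\beta_i,\beta_i'$ are complex Gaussians of variances $\theta_L,\theta_R$, independent of each other and of the $T_i$. The $\ell^1$ convergence of $(\sqrt{T_i})_i$ again allows us to let $R\to\infty$.

In the stated range of $\zeta$ we have $1-\omega=(1-\zeta\theta_L)(1+\zeta\theta_R)>0$. Given $T_i=T$, the Laplace transform of one term of~\eqref{eq:channels} is the reciprocal of
\[
(1-\zeta\theta_LT)(1+\zeta\theta_RT)-\zeta^2\theta_L\theta_RT(1-T)=1-\omega T .
\]
The range of $\zeta$ is open and $\sum_iT_i<\infty$. Hence, given the $T_i$, the exponentials of the partial sums are uniformly integrable. This proves~\eqref{eq:twotemp}.

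\textit{(iii)} Apply Theorem~\ref{thm:linear} to $F(T)=-\log(1-\omega T)$. By~\eqref{eq:twotemp},
\[
\lim_{t\to+\infty}t^{-1/2}\log\E\,\e^{\zeta\mathcal J_t}=\Lambda(\zeta),\qquad-1/\theta_R<\zeta<1/\theta_L .
\]
The function $\Lambda$ is convex and analytic, and
\[
\Lambda'(\zeta)=\frac{2\,\omega'(\zeta)}\pi\int_0^{+\infty}\frac{\dd k}{\e^{k^2}-\omega}.
\]
At the endpoints of the interval, $\omega\to1$ and $\omega'\to\pm(\theta_L+\theta_R)$. Therefore $\Lambda'$ maps the interval onto $\mathbb R$. The G\"artner--Ellis argument now applies using only these values of $\zeta$. Chebyshev's inequality gives the upper bound. For the lower bound at $j$, tilt by the $\zeta$ with $\Lambda'(\zeta)=j$; under the tilted law, $\mathcal J_t/\sqrt t\to j$ in probability.\qed

\section{Proof of Theorem~\ref{thm:polymer}}

\textit{Step 1: reduction to the network.}
We first move the phases from the edges to the vertices. Divide the amplitude on each edge by the product of the phases of that edge and of the preceding edges of its row or column, starting with the edge which enters the quadrant. This does not change the moduli of the partition functions. The two amplitudes $h,v$ which enter a vertex along its row and its column are then mapped to
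\be
\label{eq:SU11}
h'=\sqrt{1+w}\,h+\sqrt w\,\e^{\ii\phi}v,\qquad v'=\sqrt w\,\e^{-\ii\phi}h+\sqrt{1+w}\,v .
\ee
Here $\e^{\ii\phi}$ is the ratio of the two accumulated phases, so the angles $\phi$ are independent and uniform.

Fix $n$. For $i'\leq i$, let $M_{i,i'}$ be the partition function of the paths which enter the column $1$ along the row $i'$ and leave the column $n$ along the row $i$. Let $M^m$ be the lower triangular $m\times m$ matrix with these entries. Then $|Z_{m,n}|=|M_{m,1}|$.

On the other hand, \eqref{eq:vertex} is equivalent to
\[
h_{i,j-1}=\frac{h_{i,j}-s_{ij}v_{i-1,j}}{c_{ij}},\qquad v_{i,j}=\frac{-\overline{s_{ij}}\,h_{i,j}+v_{i-1,j}}{c_{ij}} .
\]
This is~\eqref{eq:SU11}, with the columns in reverse order and $\sqrt w\,\e^{\ii\phi}=-s/c$. Since $c^2=(1+w)^{-1}$, the corresponding $s_{ij}$ have density $\frac a\pi(1-|s|^2)^{a-1}$. Hence $M^m=(A^{m,n})^{-1}$ for all $m$, and $\log\|M^m\|^2=\max\eta^{m,n}$. By Proposition~\ref{prop:network} and~(S),
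\be
\label{eq:LPP}
\bigl(a\log\|M^m\|^2\bigr)_{m\leq n}\ \overset{\mathrm{law}}=\ (L_{m,n})_{m\leq n}.
\ee

\textit{Step 2: the corner entry is comparable to the norm.}
For $0<\epsilon<1/2$ and $0\leq\rho\leq1$, Parseval's identity gives
\[
\E|1+\rho\,\e^{\ii\phi}|^{-\epsilon}=\sum_{k\geq0}\binom{-\epsilon/2}k^2\rho^{2k}\leq\kappa,\qquad\kappa=\sum_{k\geq0}\binom{-\epsilon/2}k^2=1+O(\epsilon^2).
\]
Thus, for complex numbers $z,z'$ which are not both zero,
\be
\label{eq:anti}
\E|z+z'\e^{\ii\phi}|^{-\epsilon}\leq\kappa\max(|z|,|z'|)^{-\epsilon}.
\ee
In particular, all $M_{i,i'}$ with $i'\leq i$ are almost surely nonzero. Since $\E(1+w)^{-\epsilon/2}=a/(a+\epsilon/2)$, we can fix $\epsilon$ so small that $\kappa\,\E(1+w)^{-\epsilon/2}\leq1$.

Let $i'\leq i<m$, place a unit source in the row $i'$, and condition on the first $n-1$ columns. This fixes the amplitudes $h_k$ which enter the last column. In that column $v_0=0$ and
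\[
v_k=\sqrt{1+w_k}\,v_{k-1}+\sqrt{w_k}\,\e^{-\ii\phi_k}h_k,\qquad M_{k,i'}=\sqrt{1+w_k}\,h_k+\sqrt{w_k}\,\e^{\ii\phi_k}v_{k-1}.
\]
We integrate over the vertices $k=m,m-1,\dots,i$ in turn, using~\eqref{eq:anti}.
\begin{itemize}
\item At $k=m$, the average of $|M_{m,i'}|^{-\epsilon}$ is at most $\kappa\,\E[w^{-\epsilon/2}]\,|v_{m-1}|^{-\epsilon}$.
\item For $i<k<m$, the average of $|v_k|^{-\epsilon}$ is at most $|v_{k-1}|^{-\epsilon}$.
\item At $k=i$, put $D=\max(|h_i|,|v_{i-1}|)$. Then $|M_{i,i'}|\leq2\sqrt{1+w_i}\,D$, and the average of $|v_i|^{-\epsilon}$ over $\phi_i$ is at most $\kappa(\sqrt{w_i}\,D)^{-\epsilon}$.
\end{itemize}
Altogether,
\[
\E\,\Bigl|\frac{M_{i,i'}}{M_{m,i'}}\Bigr|^\epsilon\leq2^\epsilon\kappa^2\,\E\bigl[w^{-\epsilon/2}\bigr]\,\E\bigl[(1+1/w)^{\epsilon/2}\bigr]\leq C_a,
\]
where $C_a\geq1$ depends only on $a$. The bound by $C_a$ holds trivially for $i=m$.

Rotating the $m\times n$ rectangle by a half turn and reversing the paths preserves the law of the model, and exchanges $M_{i,i'}$ with $M_{m+1-i',m+1-i}$. Hence $\E|M_{m,i'}/M_{m,1}|^\epsilon\leq C_a$ as well. By the Cauchy--Schwarz inequality, $\E|M_{i,i'}/M_{m,1}|^{\epsilon/2}\leq C_a$. Since $\|M^m\|\leq\sum_{i'\leq i\leq m}|M_{i,i'}|$, we obtain
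\[
\E\biggl(\frac{\|M^m\|}{|Z_{m,n}|}\biggr)^{\epsilon/2}\leq C_am^2 .
\]

We also have $|Z_{m,n}|\leq\|M^m\|$. By Markov's inequality and a union bound,
\[
\PP\Bigl(\max_{m\leq n}\bigl|\log|Z_{m,n}|^2-\log\|M^m\|^2\bigr|>C'\log n\Bigr)\leq C_a\,n^{3-C'\epsilon/4}.
\]
Taking $C'$ large and using~\eqref{eq:LPP} gives the coupling. The Tracy--Widom limit follows from~(S), because $\log n=o(m^{1/3})$.\qed

\end{document}
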